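\documentclass{amsart}
\usepackage{amssymb,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Finf}{\mathrm{F}_\infty}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\row}{\mathsf{r}}
\newcommand{\col}{\mathsf{c}}
\newcommand{\mk}{\mathsf{m}}

\begin{document}

\title[A group without finite complete rewriting system]{A Group of Type $\mathrm{F}_\infty$ with Solvable Word Problem and No Finite Complete Rewriting System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group that has a finite complete rewriting system has a solvable word problem and is of type $\Finf$. We show that the converse fails. Our counterexample is the fundamental group of a non-terminating rewrite system on grids. It is torsion-free, its word problem is decidable in polynomial time, and it has a regular set of normal forms. To analyze it we use a criterion for peaks of arbitrary dimension that resembles source decreasingness, a confluence criterion from the theory of abstract completion. The peaks that cannot be resolved below their source give a classifying space with finitely many cells in each dimension. In dimension $d$ at least $d!$ cells are unavoidable, whereas a finite complete system would make exponentially many suffice.
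\end{abstract}

\maketitle

\section{Introduction}

A finite complete rewriting system solves the word problem of a monoid or group by the computation of normal forms, and Knuth--Bendix completion~\cite{KB70} is the standard way to search for one. Success depends on the generators. Kapur and Narendran~\cite{KN85} gave a monoid that has no such system on its usual generators but has one after a generator is added. The intrinsic question is therefore which monoids and groups have a finite complete rewriting system over \emph{some} finite generating set.

Squier~\cite{S87} proved that a solvable word problem is not enough, because the homological finiteness condition $\FP_3$ is also necessary. By work of Anick~\cite{A86}, Groves~\cite{G90}, and Kobayashi~\cite{K90}, so is $\FP_\infty$. Brown~\cite{B92} gave the topological form of this result: a group with a finite complete rewriting system is of type $\Finf$, that is, it has a classifying space with finitely many cells in each dimension.

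For monoids, $\FP_\infty$ and a solvable word problem are still not sufficient. Squier, Otto, and Kobayashi~\cite{SOK94} showed this by means of a further invariant, finite derivation type. For finitely presented groups, however, that invariant is equivalent to $\FP_3$, as Cremanns and Otto~\cite{CO96} proved. This leaves the converse of the Anick--Groves--Squier theorem for groups.

\begin{prob}\label{prob}
Does every group of type $\Finf$ with a solvable word problem have a finite complete rewriting system?
\end{prob}

We know of no earlier answer. The recent paper of Gray and Linton~\cite{GL26} still names the failure of $\FP_\infty$ as the standard obstruction. A different necessary condition is the existence of a regular cross-section, and Bodart~\cite{B24} found finitely presented groups with solvable word problem that violate it. We are not aware that any of his groups is known to be of type $\FP_\infty$. In this paper we answer Problem~\ref{prob} negatively, with a group that satisfies this condition as well.

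\begin{thm}\label{thm:main}
There is a torsion-free group $G$ with the following properties.
\begin{enumerate}
\item $G$ is of type $\Finf$. It has a presentation with $5$ generators and $20$ relators, and it acts freely on a locally finite $\mathrm{CAT}(0)$ cube complex.
\item The word problem of $G$ is decidable in polynomial time, and $G$ has a regular cross-section.
\item $G$ has no finite complete rewriting system. Neither has any group commensurable with $G$, nor any monoid that retracts onto $G$.
\end{enumerate}
\end{thm}

Our finiteness argument resembles the treatment of completion by Hirokawa, Middeldorp, Sternagel, and Winkler~\cite{HMSW19}. Instead of ordering whole conversions, they label each step with its source and resolve each local peak below that source. Their criterion, \emph{source decreasingness}, does not require termination. We apply a similar labeling to peaks consisting of any number of steps. Moreover, we allow some peaks to remain unresolved, and we count them. The following example shows what is counted.

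\begin{exa}
Consider a rectangular grid in which some crossings are marked. A row or column may be deleted if it contains no mark. If there are $d$ marks and many more than $d$ lines, then there are many independent ways to shrink the grid. For this reason only finitely many peaks remain unresolved in each dimension. On the other hand, a $d \times d$ grid with one mark in each row and each column cannot be shrunk at all, and there are $d!$ such grids. They give independent homology classes, too many for a finite complete system.
\end{exa}

Table~\ref{roadmap} shows where the parts of Theorem~\ref{thm:main} are proved.

\begin{table}[ht]
\caption{Roadmap.}\label{roadmap}
\begin{tabular}{@{}lll@{}}
\toprule
property of $G$ & method & result \\
\midrule
cubical action & link condition & Corollary~\ref{cor:aspherical} \\
type $\Finf$ & descending links & Theorem~\ref{thm:cells} \\
word problem & permuting steps & Theorem~\ref{thm:wp} \\
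regular cross-section & sorting marks & Theorem~\ref{thm:cross} \\
no finite complete system & counting cells & Theorem~\ref{thm:none} \\
\bottomrule
\end{tabular}
\end{table}

Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:sd} gives an analogue of source decreasingness in higher dimensions, and Section~\ref{sec:grid} applies it to grids. The word problem and normal forms are treated in Section~\ref{sec:wp}. Section~\ref{sec:none} excludes finite complete systems, and Section~\ref{sec:conclusion} lists what remains open. Each of Sections~\ref{sec:sd} to~\ref{sec:none} closes with a comment on the origin of its arguments.

\section{Preliminaries}\label{sec:prelim}

We use standard notions from rewriting and elementary algebraic topology.

\subsection{Rewrite Systems}

An \emph{abstract rewrite system} (ARS) is a directed graph, possibly with loops and parallel edges. Its vertices are called \emph{objects} and its edges \emph{steps}. A \emph{conversion} is a path that may traverse steps in either direction. Given a well-founded order on objects, an ARS is \emph{source decreasing} if for all steps $b \leftarrow a \to c$ there is a conversion between $b$ and $c$ in which every step has a source smaller than $a$. Source decreasing ARSs are confluent, but they need not terminate~\cite[Section~2.2]{HMSW19}.

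A \emph{finite complete rewriting system} for a monoid $M$ consists of a finite alphabet $\Sigma$ and a finite, terminating, and confluent set $\RR$ of string rewrite rules such that $\Sigma^*/{\leftrightarrow_\RR^*}$ is isomorphic to $M$. Groups are regarded as monoids. A \emph{regular cross-section} of $M$ is a regular language over a finite generating set that contains exactly one word for each element. We write $BM$ for the classifying space of $M$. The following result is due to Brown~\cite{B92}.

\begin{thm}\label{thm:brown}
Let $\RR$ be a complete rewriting system for $M$. Then $BM$ is homotopy equivalent to a CW complex that has one $d$-cell for each tuple $(w_1,\dots,w_d)$ of non-empty irreducible words such that $w_1$ is a letter and, for all $i < d$, the word $w_iw_{i+1}$ is reducible but none of its proper prefixes is.
\end{thm}

We need the number of these cells.

\begin{cor}\label{cor:exp}
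If $M$ has a finite complete rewriting system, then there is a constant $C$ such that $BM$ is homotopy equivalent to a CW complex with at most $C^d$ cells of dimension $d$, for all $d$.
\end{cor}

\begin{proof}
Consider a tuple as in Theorem~\ref{thm:brown}. A redex in $w_iw_{i+1}$ ends at the last letter, since proper prefixes are irreducible. It begins in $w_i$, since $w_{i+1}$ is irreducible. So $w_{i+1}$ is a suffix of a left-hand side. Take for $C$ the number of letters plus the total length of the left-hand sides.
\end{proof}

\subsection{Cube Complexes}

In a \emph{cube complex} we allow different faces of a cube to be identified. The \emph{link} of a vertex has one vertex for each half-edge at that vertex, and one simplex for each corner of a cube there. A simplicial complex is \emph{flag} if all finite sets of pairwise adjacent vertices span simplices. We use two standard facts.
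\begin{enumerate}
\item[(C1)] If all links of a connected cube complex are flag simplicial complexes, then its universal cover is a $\mathrm{CAT}(0)$ cube complex and hence contractible. This is Gromov's criterion; see Leary~\cite[Appendix~B]{L13} for complexes of infinite dimension.
\item[(C2)] An edge path in a $\mathrm{CAT}(0)$ cube complex is geodesic if and only if it crosses no hyperplane twice. The cubes meeting a hyperplane $H$ form a product $H \times [0,1]$, whose two sides $H \times \{0\}$ and $H \times \{1\}$ are convex subcomplexes~\cite{S95}.
\end{enumerate}
The simplicial complex without vertices is regarded as the sphere $S^{-1}$.

\section{Source Decreasingness in Higher Dimensions}\label{sec:sd}

Two commuting steps form a square, three form a cube, and so on. We record this information along with the ARS.

\begin{defi}[Cubical ARS]
A \emph{cubical ARS} is a cube complex with oriented edges, such that parallel edges of a cube point in the same direction. Thus each cube has a corner from which all its edges leave. The vertex $a$ at this corner is the \emph{source} of the cube. We require that the steps leaving this corner are distinct, and that the cube is determined by $a$ and the set $\sigma$ of these steps. We call $\sigma$ a \emph{peak} of $a$, denote the cube by $[a,\sigma]$, and parametrize it by $[0,1]^\sigma$.

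A cubical ARS is \emph{weighted} if each object has a weight in $\mathbb{N}$ such that
\begin{itemize}
\item there are finitely many objects of each weight, and finitely many steps from each object,
\item each step is either \emph{idle} (a loop) or \emph{descending} (it lowers the weight), and
\item parallel edges of a cube are both idle or both descending.
\end{itemize}
\end{defi}

An ARS with idle steps does not terminate. We therefore refine the source labeling.

\begin{defi}[Labels and Peak Complexes]
In a weighted cubical ARS, the \emph{label} of $[a,\sigma]$ is the pair $(a,\Lambda)$, where $\Lambda$ is the set of idle steps in $\sigma$. The \emph{peak complex} $P(a,\Lambda)$ is the simplicial complex whose simplices are the sets $\Delta$ of descending steps such that $\Delta \cup \Lambda$ is a peak of $a$.

The label $(a,\Lambda)$ is \emph{resolved} if $P(a,\Lambda)$ is contractible. It is \emph{critical of degree} $k + |\Lambda|$ if $P(a,\Lambda)$ is homotopy equivalent to $S^{k-1}$, where $k \geqslant 0$. The ARS is \emph{source decreasing up to critical labels} if every label is resolved or critical.
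\end{defi}

To see the connection with the confluence criterion, suppose that $P(a,\varnothing)$ is connected. Any two descending steps from $a$ are then linked by a sequence of descending steps in which consecutive members span a square. The far sides of these squares form a conversion between the two targets, and all its steps have sources of smaller weight than $a$. Contractibility demands in addition that any two such conversions can be deformed into each other below $a$, and similarly in all higher dimensions.

\begin{thm}\label{thm:sd}
Let $K$ be a weighted cubical ARS that is source decreasing up to critical labels. Then $K$ is homotopy equivalent to a CW complex with one $d$-cell for each critical label of degree $d$.
\end{thm}

\begin{proof}
We compare labels $(a,\Lambda)$ first by the weight of $a$ and then by $|\Lambda|$, and we break ties arbitrarily. Every label has finitely many predecessors, so the labels can be listed in increasing order as $\lambda_0, \lambda_1, \dots$. Let $K_i$ be the union of the cubes with labels $\lambda_j$ for $j < i$.

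Consider the faces of a cube. Setting a descending coordinate to $0$ preserves the label. Setting it to $1$ lowers the weight of the source. Setting an idle coordinate to $0$ or $1$ preserves the source and lowers the number of idle steps. In the last two cases the label decreases.

Let $\lambda_i = (a,\Lambda)$ and $P = P(a,\Lambda)$. Let $A$ be the union of the cubes $[0,1]^\Delta$ for $\Delta \in P$, glued along their common faces at the origin. Let $A_1 \subseteq A$ consist of the points that have a coordinate equal to $1$. Radial projection from the origin identifies $A_1$ with $P$, and $A$ with the cone over $P$. By the preceding paragraph, $K_{i+1}$ is obtained from $K_i$ by attaching $Z = A \times [0,1]^\Lambda$ along
\[
Z_1 = \bigl(A_1 \times [0,1]^\Lambda\bigr) \cup \bigl(A \times \partial [0,1]^\Lambda\bigr).
\]
The space $Z$ is contractible, and $Z_1$ is the join of $P$ and $S^{|\Lambda|-1}$. We distinguish two cases.
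\begin{itemize}
\item If $\lambda_i$ is resolved, then $Z_1$ is contractible. Hence $K_{i+1}$ deformation retracts onto $K_i$.
\item If $\lambda_i$ is critical of degree $d$, then $Z_1$ is homotopy equivalent to $S^{d-1}$. Hence $K_{i+1}$ is homotopy equivalent, relative to $K_i$, to $K_i$ with one $d$-cell attached.
\end{itemize}
By induction and cellular approximation we obtain CW complexes $L_0 \subseteq L_1 \subseteq \cdots$ with the stated cells, together with homotopy equivalences $K_i \to L_i$ that extend each other. Their union induces isomorphisms on all homotopy groups, so it is a homotopy equivalence.
\end{proof}

The labeling resembles that of~\cite{HMSW19}, which builds on the source labeling of van Oostrom~\cite{vO08}. Theorem~\ref{thm:sd} is at the same time a variant, admitting loops, of the descending link arguments of Brown~\cite{B87} and of Bestvina and Brady~\cite{BB97}. We claim no novelty for its topological content.

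\section{Grid Rewriting}\label{sec:grid}

A pair $(m,n)$ of natural numbers is pictured as a grid with $m$ rows and $n$ columns, where $m = 0$ and $n = 0$ are allowed. Rows and columns are both called \emph{lines}.

\begin{defi}[Grid System]\label{def:grid}
The objects of the ARS $\GG$ are the pairs $(m,n)$. For $1 \leqslant i \leqslant m$ and $1 \leqslant j \leqslant n$ there are the following steps:
\[
\row_i\colon (m,n) \to (m-1,n) \qquad
\col_j\colon (m,n) \to (m,n-1) \qquad
\mk_{ij}\colon (m,n) \to (m,n)
\]
We call $\row_i$ and $\col_j$ \emph{deletions} and $\mk_{ij}$ a \emph{mark}. The pairs of steps in \emph{conflict} are
\[
\{\row_i,\row_{i+1}\} \qquad \{\col_j,\col_{j+1}\} \qquad \{\row_i,\mk_{ij}\} \qquad \{\col_j,\mk_{ij}\}.
\]
A \emph{peak} of $(m,n)$ is a set of steps from $(m,n)$ without conflicts.
\end{defi}

So a peak deletes no two adjacent lines, and no line that contains one of its marks.

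Let $s\colon a \to b$ belong to a peak $\sigma$. We define the peak $\sigma/s$ of $b$ by removing $s$ from $\sigma$ and renumbering. If $s = \row_i$, then row indices greater than $i$ are decreased by one. If $s = \col_j$, then the same is done for columns. If $s$ is a mark, then no index changes. Renumbering creates no conflict, because the neighbors of a deleted line are not deleted by $\sigma$.

For every peak $\sigma$ of $a$ we take a cube $[a,\sigma]$. In direction $s$, we identify its $0$-face with $[a,\sigma \setminus \{s\}]$ and its $1$-face with $[b,\sigma/s]$. These identifications are consistent, since renumbering after two steps does not depend on their order. In this way $\GG$ becomes a cubical ARS. It is weighted by $m+n$, and its idle steps are the marks. It is connected and locally finite.

\begin{defi}
The group $G$ is the fundamental group of $\GG$ at the object $(0,0)$.
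\end{defi}

We first show that $\GG$ is a classifying space for $G$.

\begin{lem}\label{lem:flag}
All links of $\GG$ are flag simplicial complexes.
\end{lem}

\begin{proof}
The half-edges at $(m,n)$ are of three kinds. There are the initial half-edges of the steps from $(m,n)$, and the terminal half-edges $\overline{\mk}_{ij}$ of the marks. Finally, there are the terminal half-edges of the deletions that arrive from $(m+1,n)$ or $(m,n+1)$. We view the latter as \emph{insertions} of a line into one of the $m+1$ gaps for rows or the $n+1$ gaps for columns. Call two distinct half-edges \emph{compatible} unless they are
\begin{itemize}
\item in conflict, where $\overline{\mk}_{ij}$ is read as $\mk_{ij}$,
\item the two half-edges $\mk_{ij}$ and $\overline{\mk}_{ij}$ of one mark, or
\item an insertion into a gap and the deletion of a line bordering that gap.
\end{itemize}
We claim that the corners of cubes at $(m,n)$ correspond bijectively to the sets of pairwise compatible half-edges. This implies the lemma.

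A corner of $[a,\sigma]$ is given by the set $\tau \subseteq \sigma$ of steps already performed. The steps in $\tau$ contribute terminal half-edges and the other steps contribute initial ones. The neighbors of a line deleted by $\tau$ are not deleted by $\sigma$. Hence the lines deleted by $\tau$ lie in different gaps of the remaining grid, and no line bordering one of these gaps is still to be deleted. Since $\sigma$ has no conflicts, it follows that the half-edges at the corner are distinct and pairwise compatible.

Conversely, consider a set of pairwise compatible half-edges. Carrying out its insertions produces a grid $a$. After renumbering, the half-edges determine a set $\sigma$ of steps from $a$, and the terminal ones determine a subset $\tau$. The inserted lines are not adjacent to each other or to another deleted line, and they contain no mark. Any other conflict in $\sigma$ would be a conflict between the given half-edges. So $\sigma$ is a peak, and the corner $\tau$ of $[a,\sigma]$ has the given half-edges. It is the only such corner, as $a$, $\sigma$, and $\tau$ were forced.
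\end{proof}

With (C1) we obtain the following.

\begin{cor}\label{cor:aspherical}
The complex $\GG$ is a classifying space for $G$. Its universal cover is a locally finite $\mathrm{CAT}(0)$ cube complex on which $G$ acts freely.
\end{cor}

Next we determine the peak complexes. Let $I_\ell$ be the simplicial complex of those subsets of $\{1,\dots,\ell\}$ that contain no two consecutive numbers.

\begin{lem}\label{lem:path}
If $\ell \equiv 1 \pmod 3$, then $I_\ell$ is contractible. Otherwise $I_\ell$ is homotopy equivalent to $S^{k-1}$ with $k = \lceil \ell/3 \rceil$.
\end{lem}

\begin{proof}
We have $I_0 = S^{-1}$ and $I_2 = S^0$, and $I_1$ is a point. Let $\ell \geqslant 3$. The simplices avoiding $2$ form a cone with apex $1$. The simplices avoiding $1$ and $3$ form a cone with apex $2$. These cones cover $I_\ell$ and intersect in a copy of $I_{\ell-3}$. Hence $I_\ell$ is homotopy equivalent to the suspension of $I_{\ell-3}$, and the claim follows by induction.
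\end{proof}

\begin{exa}
The peak complex $P((4,0),\varnothing)$ is the path $\row_3, \row_1, \row_4, \row_2$, so this label is resolved. In particular, the conflicting steps $\row_1$ and $\row_2$ are connected below their source by way of $\row_4$. At $(3,0)$ the step $\row_2$ commutes with no other step, and the label $((3,0),\varnothing)$ is critical of degree $1$.
\end{exa}

A \emph{pattern} $\Pi$ is a grid together with a set of marks that meets every line. We write $|\Pi|$ for its number of marks and $l(\Pi)$ for its number of lines. The grid $(0,0)$ without marks is a pattern. Every label has a pattern, obtained by removing all unmarked lines. Let
\[
p(t) = 1 + 2t + 2t^2 + 2t^3 + \cdots
\]
and define the numbers $e_d$ by
\begin{equation}\label{eq:series}
\sum_{d \geqslant 0} e_d\, t^d \;=\; \sum_{\Pi} t^{|\Pi|}\, p(t)^{l(\Pi)+2}.
\end{equation}
Since $l(\Pi) \leqslant 2|\Pi|$, there are only finitely many patterns with a given number of marks. So each $e_d$ is finite.

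\begin{thm}\label{thm:cells}
The ARS $\GG$ is source decreasing up to critical labels, and it has $e_d$ critical labels of degree $d$. Consequently, $G$ has a classifying space with $e_d$ cells of dimension $d$, and is of type $\Finf$.
\end{thm}

\begin{proof}
Consider a label with pattern $\Pi$. The marked rows divide the unmarked rows into runs of consecutive rows, which may be empty. The same holds for columns. Altogether there are $l(\Pi)+2$ runs, and the labels with pattern $\Pi$ correspond bijectively to the choices of their lengths.

Only unmarked lines can be deleted, and deletions in different runs are never in conflict. So the peak complex is the join of the complexes $I_\ell$, one for each run, where $\ell$ is the length of the run. We apply Lemma~\ref{lem:path}. If some run has length $\ell \equiv 1 \pmod 3$, then the join is contractible and the label is resolved. Otherwise the join is homotopy equivalent to a sphere, and the label is critical of degree $|\Pi| + \sum \lceil \ell/3 \rceil$.

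In a critical label, a run contributes $0$ to the degree if its length is $0$. It contributes $k \geqslant 1$ if its length is $3k-1$ or $3k$. Hence each run accounts for a factor $p(t)$, and the critical labels are counted by~\eqref{eq:series}. The last claim follows from Theorem~\ref{thm:sd} and Corollary~\ref{cor:aspherical}.
\end{proof}

\begin{exa}\label{exa:presentation}
The empty pattern contributes $p(t)^2 = 1 + 4t + 8t^2 + \cdots$ to~\eqref{eq:series}. The pattern with one mark contributes $t\,p(t)^4 = t + 8t^2 + \cdots$. There are four patterns with two marks: one on $(1,2)$, one on $(2,1)$, and two on $(2,2)$. So $e_0 = 1$, $e_1 = 5$, and $e_2 = 20$. Hence $G$ has a presentation with $5$ generators and $20$ relators.
\end{exa}

The part of $\GG$ without columns is a well-known classifying space for Thompson's group $F$. For this part, the arguments of this section go back to Brown and Geoghegan~\cite{BG84} and to Farley~\cite{F03}. Lemma~\ref{lem:path} is due to Kozlov~\cite{K99}. What matters for our purpose is the combination of two directions with marks at their crossings.

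\section{The Word Problem and Normal Forms}\label{sec:wp}

Conversions in $\GG$ can be shortened by permuting and canceling steps.

\begin{thm}\label{thm:wp}
The word problem of $G$ is decidable in polynomial time.
\end{thm}

\begin{proof}
Represent each member of a finite generating set by a closed conversion at $(0,0)$. A word of length $N$ then becomes a closed conversion of length $O(N)$.

Suppose two consecutive edges of a conversion meet in compatible half-edges, in the sense of the proof of Lemma~\ref{lem:flag}. Then they form a corner of a unique square, and we can \emph{swap} them, that is, replace them by the other two sides. Testing compatibility and swapping only require comparing indices and changing them by one.

We read the conversion from left to right. We maintain a conversion $\gamma$ that is homotopic to the part read so far, with fixed endpoints, and that lifts to a geodesic in the universal cover. Given the next edge $s$, we swap it to the left through $\gamma$ as long as possible. If at some point it is preceded by its inverse, we cancel the two edges and continue with the resulting conversion. Otherwise we continue with $\gamma s$.

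If a cancellation occurs, then the result has length $|\gamma|-1$ and its lift ends at a neighbor of the previous endpoint. So the lift is geodesic. It remains to show that a cancellation does occur whenever the lift of $\gamma s$ is not geodesic. In that case, by (C2), the hyperplane $H$ crossed by $s$ is also crossed by an edge $s'$ of $\gamma$. The part of $\gamma$ after $s'$ is a geodesic between two vertices on the same side of $H \times [0,1]$, so it stays in that side. Hence $s$ can be swapped through this part, after which it cancels $s'$.

The input is trivial in $G$ if and only if the final conversion $\gamma$ is empty. There are $O(N^2)$ swaps, and all indices are bounded by $O(N)$.
\end{proof}

To obtain regular normal forms we describe $G$ algebraically. A \emph{dyadic map} is an increasing piecewise linear homeomorphism between compact intervals with dyadic endpoints, whose slopes are powers of $2$ and whose finitely many breakpoints are dyadic. Any two such intervals are related by a dyadic map. Thompson's group $F$ consists of the dyadic maps from $[0,1]$ to itself, and it is torsion-free~\cite{CFP96}. It acts on the set $D$ of dyadic rationals in $(0,1)$.

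A \emph{chart} of an interval $J$ is a dyadic map $f\colon [0,m+1] \to J$. Its \emph{lines} are the points $f(1),\dots,f(m)$. To \emph{delete} the $i$-th line, we precompose $f$ with the dyadic map $[0,m] \to [0,m+1]$ that has slope $2$ on $[i-1,i]$ and slope $1$ elsewhere. The charts of $[0,1]$ form a cube complex $\widetilde{Y}$, with a cube for each set of deletions of pairwise non-adjacent lines. This is the Stein--Farley complex of $F$, which is contractible~\cite{F03}. The group $F$ acts freely on $\widetilde{Y}$ by postcomposition. The quotient is the subcomplex $Y$ of $\GG$ on the objects $(m,0)$.

\begin{lem}\label{lem:wreath}
Let $X = D \times D$, and let $\Z[X]$ be the free abelian group on $X$. Then $G \cong \Z[X] \rtimes (F \times F)$, where $F \times F$ acts on $X$ componentwise. In particular, $G$ is torsion-free.
\end{lem}

\begin{proof}
The cubes of $\GG$ without marks form a copy of $Y \times Y$. Collapsing all idle coordinates retracts $\GG$ onto it. Hence $G \cong \pi_1(\GG') \rtimes (F \times F)$, where $\GG'$ is the covering of $\GG$ whose vertices are the pairs $(f,f')$ of charts. To the loop $\mk_{ij}$ at $(f,f')$ we assign the \emph{position} $(f(i),f'(j)) \in X$.

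The subcomplex $\widetilde{Y} \times \widetilde{Y}$ of $\GG'$ is contractible and contains all vertices. So $\pi_1(\GG')$ is generated by the loops, and the squares outside this subcomplex give the defining relations:
\begin{itemize}
\item two loops with the same position are equal if their vertices are joined by a deletion, and
\item two loops at the same vertex commute.
\end{itemize}
A chart that has $x$ as a line amounts to a chart of $[0,x]$ and a chart of $[x,1]$. Since $\widetilde{Y}$ is connected, any two such charts are connected by deletions and insertions of other lines. Hence all loops with the same position are equal. Moreover, any two points of $D$ are lines of a common chart. So every position occurs and all loops commute. It follows that $\pi_1(\GG') \cong \Z[X]$, and $F \times F$ permutes the generators according to their positions.
\end{proof}

\begin{thm}\label{thm:cross}
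The group $G$ has a regular cross-section.
\end{thm}

\begin{proof}
Choose $g \in F$ with $g(\frac12) = \frac34$ and $g(x) > x$ for all $x \in (0,1)$. The images of $[\frac12,\frac34)$ under the powers of $g$ partition $(0,1)$. Choose $h_0, h_1 \in F$ that map $[\frac12,\frac34]$ affinely onto its left and right half, and $h \in F$ with $h(\frac12) = \frac58$. We use these elements as letters and define the regular languages
\[
W = \{\varepsilon\} \cup \{h_0,h_1\}^*h, \qquad
U = \bigl(g^* \cup (g^{-1})^+\bigr)\,W, \qquad
U_+ = g^*W \setminus \{\varepsilon\}.
\]
Evaluation at $\frac12$ maps $W$ bijectively onto $D \cap [\frac12,\frac34)$. Hence it maps $U$ bijectively onto $D$, and $U_+$ bijectively onto $D \cap (\frac12,1)$.

We indicate the second factor of $F \times F$ by primes, order $X$ lexicographically, and let $o = (\frac12,\frac12)$. Evaluation at $o$ maps $UU'$ bijectively onto $X$. It maps $V = U_+U' \cup U_+'$ bijectively onto $\{x \in X \mid x > o\}$. By Guba and Sapir~\cite{GS97}, the group $F$ has a regular cross-section $L$. Let $z$ be the generator $o$ of $\Z[X]$ and let $Z = z^+ \cup (z^{-1})^+$. We claim that
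\[
\bigl(\{\varepsilon\} \cup UU'Z\,(VZ)^*\bigr)\,LL'
\]
is a cross-section of $\Z[X] \rtimes (F \times F)$.

A word of this language has the form $v_1z^{k_1} \cdots v_nz^{k_n}u$ with all $k_i \neq 0$. Writing $q_i = v_1 \cdots v_i$, it represents the pair $(\sum_i k_i \cdot q_io,\; q_nu)$. Since $F \times F$ preserves the order on $X$, we have $q_1o < \cdots < q_no$. Conversely, every element has a unique expression $(\sum_i k_i \cdot x_i,\; q)$ with $x_1 < \cdots < x_n$ and all $k_i \neq 0$. The equations $q_io = x_i$ have unique solutions $v_1 \in UU'$ and $v_2,\dots,v_n \in V$, found one after the other. Then $q_nu = q$ has a unique solution $u \in LL'$.
\end{proof}

The algorithm in Theorem~\ref{thm:wp} is the usual cancellation along hyperplanes. Lemma~\ref{lem:wreath} exhibits $G$ as a permutational wreath product. Finiteness properties of such products were studied by Bartholdi, de Cornulier, and Kochloukova~\cite{BCK15}, and their results give a second proof that $G$ is of type $\Finf$. The proof in Section~\ref{sec:grid} does not depend on this description, and it yields the exact number of cells needed (Theorem~\ref{thm:exact} below).

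\section{Absence of Finite Complete Systems}\label{sec:none}

Among the critical labels of degree $d$ are the $d!$ permutation matrices. We show that no other classifying space can avoid the corresponding cells.

\begin{lem}\label{lem:betti}
For every field $\Bbbk$ and all $d \geqslant 1$ we have $\dim H_d(G;\Bbbk) \geqslant d!$.
\end{lem}

\begin{proof}
By Corollary~\ref{cor:aspherical} we may compute in the cellular chain complex of $\GG$. We order the steps of a peak by listing first the row deletions, then the column deletions, and then the marks, each in lexicographic order of their indices. Renumbering preserves this order. So if $\sigma$ consists of the steps $s_k\colon a \to b_k$, in this order, then
\begin{equation}\label{eq:boundary}
\partial[a,\sigma] = \sum_k (-1)^{k-1}\bigl([b_k,\sigma/s_k] - [a,\sigma \setminus \{s_k\}]\bigr).
\end{equation}
The $k$-th term vanishes if $s_k$ is a mark. Hence, for every permutation $\pi$ of $\{1,\dots,d\}$, the cube
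\[
T_\pi = [(d,d),\{\mk_{1\pi(1)},\dots,\mk_{d\pi(d)}\}]
\]
is a cycle.

Let $\varphi_\pi$ be the $d$-cochain that has the value $1$ on every cube whose peak consists of $d$ marks with the same pattern as $T_\pi$, and the value $0$ on all other $d$-cubes. Deleting an unmarked line does not change the pattern. So $\varphi_\pi$ takes the same value on the two cubes in each term of~\eqref{eq:boundary}, and hence it is a cocycle. Finally, $\varphi_\pi(T_\rho)$ is $1$ if $\pi = \rho$ and $0$ otherwise. Therefore the homology classes of the $d!$ cycles $T_\pi$ are linearly independent.
\end{proof}

A monoid $M$ \emph{retracts} onto $G$ if there are homomorphisms $G \to M \to G$ whose composition is the identity. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

\begin{thm}\label{thm:none}
No monoid that retracts onto $G$, and no group commensurable with $G$, has a finite complete rewriting system.
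\end{thm}

\begin{proof}
Suppose $M$ has a finite complete rewriting system, and let $C$ be as in Corollary~\ref{cor:exp}.
\begin{itemize}
\item If $M$ retracts onto $G$, then $H_d(G;\Q)$ embeds into $H_d(BM;\Q)$. Lemma~\ref{lem:betti} yields $d! \leqslant C^d$.
\item Suppose $M$ is a group, and $H$ is a subgroup of index $n$ in $M$ that is isomorphic to a subgroup of finite index in $G$. Passing to a covering space gives a classifying space for $H$ with at most $nC^d$ cells of dimension $d$. By transfer, $H_d(H;\Q)$ maps onto $H_d(G;\Q)$. Lemma~\ref{lem:betti} yields $d! \leqslant nC^d$.
\end{itemize}
Both inequalities fail for large $d$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. Part~(1) consists of Corollary~\ref{cor:aspherical}, Theorem~\ref{thm:cells}, and Example~\ref{exa:presentation}. Part~(2) consists of Theorems~\ref{thm:wp} and~\ref{thm:cross}, and part~(3) is Theorem~\ref{thm:none}. Torsion-freeness was shown in Lemma~\ref{lem:wreath}.

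Gray and Linton~\cite{GL26} say that a group \emph{stably} admits a finite complete rewriting system if its free product with some finitely generated free group admits one. Such a free product retracts onto the group. Moreover, a finite fair run of completion ends with a complete presentation of its input~\cite[Section~3]{HMSW19}. Hence we obtain the following.

\begin{cor}
The group $G$ does not stably admit a finite complete rewriting system. Knuth--Bendix completion has no finite fair run on any finite monoid presentation of $G$, whatever the reduction order.
\end{cor}

Finally we show that the count of critical labels is optimal in every dimension.

\begin{thm}\label{thm:exact}
The group $H_d(G;\Z)$ is free abelian of rank $e_d$. Hence every classifying space for $G$ has at least $e_d$ cells of dimension $d$.
\end{thm}

\begin{proof}
The non-vanishing terms of~\eqref{eq:boundary} preserve the pattern. So the chain complex of $\GG$ is a direct sum with one summand for each pattern $\Pi$. A cube with pattern $\Pi$ amounts to one cube of $Y$ for each of its $l(\Pi)+2$ runs. By~\eqref{eq:boundary}, the summand is the tensor product of $l(\Pi)+2$ copies of the chain complex of $Y$, shifted in degree by $|\Pi|$. Brown and Geoghegan~\cite{BG84} proved that $H_k(F;\Z) \cong \Z^2$ for all $k \geqslant 1$. So the homology of $Y$ is free abelian, with ranks given by $p(t)$. The K\"unneth formula now yields~\eqref{eq:series}.
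\end{proof}

The exponential bound of Corollary~\ref{cor:exp} is implicit in the work of Anick~\cite{A86} and Brown~\cite{B92}, but we have not seen it used as an obstruction for groups. That a product of two linear orders has factorially many types of finite subsets is familiar from the theory of oligomorphic permutation groups~\cite{C90}. To our knowledge, Theorem~\ref{thm:none} and the resulting answer to Problem~\ref{prob} are new.

\section{Conclusion}\label{sec:conclusion}

We have shown that type $\Finf$, a polynomial-time word problem, and a regular cross-section together do not guarantee that a group has a finite complete rewriting system. Labeling peaks by their source gave a minimal classifying space for our example, and this space has more cells than any finite complete system allows.

The argument needs homology in infinitely many dimensions. It therefore does not decide whether every group with a \emph{finite} classifying space and a solvable word problem has a finite complete rewriting system. Nor does it settle the corresponding question for automatic groups~\cite[Problem~91]{RTA}. It does show that an automatic group whose Betti numbers grow faster than exponentially would be a counterexample. Finally, the irreducible words of a complete system are closed under taking factors, which we have not required of our cross-section. We do not know whether $G$ has an infinite complete rewriting system, over a finite alphabet, whose left-hand sides form a regular language.

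\end{document}
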